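\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Tb}{{\mathbb T}}
\newcommand{\Kb}{{\mathbb K}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\rh}{{\rm h}}
\newcommand{\rH}{{\rm H}}
\newcommand{\hsup}{{\rm h}_{\sup}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rokhlin Entropy and Determinant]{Algebraic Actions of Arbitrary Groups, Rokhlin Entropy and Fuglede-Kadison Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

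\begin{abstract}
Let $\Gamma$ be any countably infinite group and $f$ a square matrix over $\Zb\Gamma$ with nonzero Fuglede-Kadison determinant. We show that the product of the associated algebraic action with a Bernoulli shift of base entropy $b\ge \tau(\log^+|f^{-1}|)$ has the same Rokhlin entropy as the Bernoulli shift of base entropy $b+\log\det f$. The Bernoulli factor can be omitted if the action is free and the columns of $f^{-1}$ have $\ell^2$-norm at most $1$. When $\Gamma$ is amenable and $f^{-1}$ is square-summable, the action, if free, is itself Bernoulli with entropy $\log\det f$. We also construct a free algebraic action of an abelian group which has completely positive entropy and is not Bernoulli.
\end{abstract}

\maketitle

\section{Introduction}

The determinant formula for the entropy of principal algebraic actions raises two questions. One is whether it has a form valid for all groups, since its known proofs count points in finite models of the group. The other is whether the determinant governs the measurable isomorphism class of the action, and not only its entropy.

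Let $\Gamma$ be a countably infinite group, let $f\in M_n(\Zb\Gamma)$, and put $\Tb=\Rb/\Zb$ and $V=\Gamma\times\{1,\dots,n\}$. The matrix $f$ acts by left convolution on $\ell^2(V)$ and on $\Tb^V$. The compact group
$$X_f=\{x\in\Tb^V: fx=0\}$$
is the Pontryagin dual of $(\Zb\Gamma)^n/(\Zb\Gamma)^nf$. We equip it with Haar measure and the right shift action of $\Gamma$. Let $\cL\Gamma$ be the group von Neumann algebra, and let $\tau$ be the canonical trace of $M_n(\cL\Gamma)$ with $\tau(1)=n$. The Fuglede-Kadison determinant is $\det f=\exp\tau(\log|f|)$, with $\log 0=-\infty$. In particular, $\det f>0$ forces $f$ to be injective on $\ell^2(V)$.

For $\Gamma=\Zb^d$ and $n=1$ the determinant is the Mahler measure, and Lind, Schmidt and Ward \cite{LSW} proved that $X_f$ has entropy $\log\det f$ if $f\ne0$. After partial results of Deninger \cite{Den} and of Deninger and Schmidt \cite{DS}, Li \cite[Theorem 1.1]{Li} proved this formula for all amenable $\Gamma$ and all $f\in\Zb\Gamma$ invertible in $\cL\Gamma$. Li and Thom \cite{LT} weakened invertibility to injectivity. Hayes \cite{Hay16} obtained the formula for sofic entropy, for all sofic $\Gamma$ and all injective $f$, extending work in the residually finite case such as \cite{Bow11, BL}.

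For a general group one has Seward's {\it Rokhlin entropy} $\rh$. For a free action it is the infimum of the Shannon entropies of generating partitions. It dominates sofic entropy, and it is the classical entropy when $\Gamma$ is amenable \cite{AS}. Write $B_b$ for the Bernoulli shift with base entropy $b\in[0,\infty)$. Seward \cite{Sew2} showed that
\begin{equation}\label{E-Bernoulli}
\rh(B_b)=\min(b,\hsup(\Gamma)),
\end{equation}
where $\hsup(\Gamma)$ is the supremum of the finite Rokhlin entropies of free ergodic actions of $\Gamma$. It is infinite for sofic $\Gamma$.

Bowen asked whether the Rokhlin entropy of a principal algebraic action is $\log\det f$ \cite{Bow20}; see also \cite[Section 10]{Bow18}. For sofic groups Hayes's theorem gives the lower bound, and the difficulty is to construct efficient generating partitions. The answer is affirmative, over sofic groups, for the lopsided elements with an orderability condition whose actions were shown to be Bernoulli by Lind and Schmidt \cite{LS} and by Li and Liu \cite{LL}. Bounds for other algebraic actions appear in \cite{GS}, and exact values for certain Gibbs measures in \cite{Alp}.

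We prove the following formula, in which nothing is assumed about the group.

\begin{theorem}\label{T-main}
Let $\Gamma$ be a countably infinite group, let $f\in M_n(\Zb\Gamma)$ with $\det f>0$, and let $0\le b<\infty$. Assume one of the following:
\begin{enumerate}
\item[(i)] $b\ge\tau(\log^+|f^{-1}|)$;
\item[(ii)] the columns of $f^{-1}$ lie in $\ell^2(V)$ and have norm at most $1$.
\end{enumerate}
If $b=0$, assume also that the action on $X_f$ is free. Then
$$\rh(X_f\times B_b)=\rh(B_{b+\log\det f})=\min\big(b+\log\det f,\ \hsup(\Gamma)\big).$$
\end{theorem}

The threshold in (i) is finite, because $\det f>0$. If $\Gamma$ is sofic, then every injective $f$ has $\det f\ge1$ \cite{ES}. If $\Gamma$ is amenable, entropy is additive, so one can cancel $b$ and recover the formulas of Li and of Li and Thom. None of the earlier determinant formulas is used in the proof. For sofic groups we get a partial answer to Bowen's question.

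\begin{corollary}\label{C-sofic}
Let $\Gamma$ be a countably infinite sofic group and let $f\in M_n(\Zb\Gamma)$ be injective on $\ell^2(V)$. Then $\rh(X_f\times B_b)=\log\det f+b$ for every $b>0$ satisfying {\rm (i)}. If the action on $X_f$ is free, then
$$\log\det f\le \rh(X_f)\le\tau(\log^+|f|),$$
and if moreover {\rm (ii)} holds, then $\rh(X_f)=\log\det f$.
\end{corollary}

Condition (ii) holds for every lopsided $f\in\Zb\Gamma$, that is, whenever one coefficient is larger in absolute value than the sum of the absolute values of the others. It also holds for the harmonic model of the free group of rank two.

Some restriction on $b$ is necessary in Theorem~\ref{T-main}. There are a finitely generated group and a square matrix $f$ over its integral group ring with $0<\det f<1$ \cite{OAI}, and for small $b>0$ the last expression in the theorem is then negative. We do not settle whether $b=0$ is allowed for all free $X_f$ over sofic groups. By Corollary~\ref{C-sofic}, this remaining part of Bowen's question is equivalent to the identity $\rh(X_f\times B_b)=\rh(X_f)+b$, an instance of the additivity problem for Rokhlin entropy.

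On the second question, the conclusion of Li's theorem can be strengthened to an isomorphism, under a hypothesis weaker than invertibility in $\cL\Gamma$.

\begin{theorem}\label{T-iso}
Let $\Gamma$ be a countably infinite group and let $f\in M_n(\Zb\Gamma)$ have an inverse with entries in $\ell^2(\Gamma)$. Then $X_f\times\Tb^V$ is measurably isomorphic to the Bernoulli shift $\Tb^V$. If $\Gamma$ is amenable and the action on $X_f$ is free, then $X_f$ is measurably isomorphic to $B_{\log\det f}$. Freeness is automatic if $\Gamma$ is torsion-free and $X_f\neq0$.
\end{theorem}

Hayes \cite{Hay21} had realized $X_f$ as a factor of a Bernoulli shift for certain lopsided and harmonic $f$, under orderability assumptions. For $\Zb^d$, Rudolph and Schmidt \cite{RS} proved that every algebraic action with completely positive entropy is Bernoulli. Whether this extends to amenable groups is recorded as open in \cite{Hay21, LL}. It does not.

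\begin{theorem}\label{T-example}
There are a countable abelian group $\Gamma$ and a closed shift-invariant subgroup $X$ of $\Fb_2^\Gamma$ such that the action on $X$, with Haar measure, is free and has completely positive entropy, but is not a factor of a Bernoulli shift.
\end{theorem}

The proof of Theorem~\ref{T-main} has three steps.

The first step, in Section~\ref{S-torus}, identifies $\rh(X_f\times B_b)$ with the cost $\rho(f,b)$ of describing a point $(z,\beta)$ of $\Tb^V\times B_b$ to someone who knows $fz$. This quantity also makes sense for stationary random integer matrices.

The second step, in Section~\ref{S-minors}, constructs nested random minors of $f$ with nonzero determinants. They let us pass from $f$ to a permutation matrix by changing a sparse set of rows at a time.

The third step, in Section~\ref{S-exchange}, shows that changing a set of rows of density $\delta$ is compensated by moving the change of $\log\det$ into the Bernoulli factor. The error is exponentially small in $1/\delta$, so the total error along the path tends to $0$. This step adapts several ideas from information theory: Shannon's random codes, dithered quantization and triangular precoding (see \cite{Zam}), and the use of stored data as a source of randomness, as in bits-back coding \cite{HvC} and asymmetric numeral systems \cite{Duda}.

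Background is collected in Section~\ref{S-prelim}. Theorem~\ref{T-main} and its consequences are proved in Section~\ref{S-proof}, Theorem~\ref{T-iso} in Section~\ref{S-iso}, and Theorem~\ref{T-example} in the appendix.

The identity of $\Gamma$ is denoted by $o$, and the shift is $(\gamma x)_s=x_{s\gamma}$. Null sets are ignored, and ``free'' means essentially free. Integer parts $\lfloor\cdot\rfloor$ and fractional parts $\{\cdot\}$ are taken coordinatewise. The lift of $z\in\Tb^V$ to $[-\frac12,\frac12)^V$ is denoted by $\tilde z$.

\section{Preliminaries}\label{S-prelim}

\subsection{Background on Rokhlin Entropy}

A {\it system} is a standard probability space with a measure-preserving action of $\Gamma$. A {\it process} on a system $Z$ is an equivariant measurable map $y$ from $Z$ to a shift space $E^\Gamma$; we regard $E^V$ as $(E^n)^\Gamma$. If $E$ is countable, $\rH(y)$ denotes the Shannon entropy of $y_o$. For a {\it real} process, meaning one with values in $\Rb^V$, put $\|y\|=(\Eb|y_o|^2)^{1/2}$. A process is {\it determined} by some other processes if it is measurable with respect to them.

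For a process $y$ on a free system $Z$, the relative Rokhlin entropy $\rh(Z\,|\,y)$ is the infimum of $\rH(\alpha)$ over the countably valued processes $\alpha$ such that $\alpha$ and $y$ generate the $\sigma$-algebra of $Z$. This agrees with the usual definition also for nonergodic $Z$ \cite[Corollary 1.4]{AS}. The next result allows us to use independent auxiliary randomness at no cost.

\begin{theorem}[{\cite[Corollary 1.3]{SewWC}}]\label{T-Seward}
Let $y$ be a process on a free system $Z$, and let $\Theta$ be a Bernoulli shift with any standard base and coordinate process $\theta$. Then $\rh(Z\times\Theta\,|\,y,\theta)=\rh(Z\,|\,y)$.
\end{theorem}

Up to isomorphism $B_b$ depends only on $b$ \cite{SewIso}. Thus $B_{a+b}\cong B_a\times B_b$, and we may take the base of $B_b$ to be a finite subset of $\Zb$.

We shall correct approximations in two ways. First, if $\beta$ has a fixed finite alphabet and $\Pb(\hat\beta_o\ne\beta_o)$ is small, then $\beta$ is determined by $\hat\beta$ and a process of small entropy. Second, for real processes $y$ and $y'$,
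\begin{equation}\label{E-recover}
y \text{ is determined by } y \bmod 1,\ \ y'\ \text{ and }\ \lfloor y+y'\rfloor .
\end{equation}
This will be combined with the following lemma.

\begin{lemma}\label{L-round}
For every $\eps>0$ there is $\kappa>0$ with the following property. Let $u,y$ be real processes with $\|y\|<\kappa$. Suppose that every coordinate of $u$ is uniform on $[0,1)$, or that $u\equiv\frac12$. Then $\rH(\lfloor u+y\rfloor)<\eps$.
\end{lemma}
\begin{proof}
Take $\kappa<\frac14$. Separating the cases $|y_v|\le\sqrt\kappa$ and $|y_v|>\sqrt\kappa$ gives $\Eb|\lfloor u_v+y_v\rfloor|\le2\sqrt\kappa+2\kappa$. The entropy of an integer random variable tends to $0$ with its first absolute moment.
\end{proof}

\subsection{Background on Random Operators and Determinants}

Let $\Omega$ be a Bernoulli shift with atomless base and coordinate process $\omega$. Let $\cM$ be the von Neumann algebra of essentially bounded measurable maps $\omega\mapsto T_\omega\in B(\ell^2(V))$ whose matrices satisfy $T_{\gamma\omega}(v,v')=T_\omega(v\gamma,v'\gamma)$, where $(s,j)\gamma=(s\gamma,j)$. It contains $M_n(\cL\Gamma)$, and $\tau$ extends to the faithful normal trace
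$$\tau(T)=\sum_{j=1}^n\Eb\, T((o,j),(o,j)).$$
Put $\|T\|_2=\tau(T^*T)^{1/2}$, and write $\diag\, T$ for the diagonal part of $T$. To {\it enlarge} $\Omega$ is to replace it by its product with another Bernoulli shift. This embeds $\cM$ in the new algebra, preserving the trace.

A {\it random set} is a family $D=(D_\omega)$ of subsets of $V$ whose coordinate projection $p_D$ belongs to $\cM$. Its {\it density} is $|D|=\tau(p_D)$. Since $\Omega$ is ergodic, two random sets of equal density are related by a measurable equivariant bijection.

We use closed operators affiliated with $\cM$. For such an operator $T=Tp_D$, regarded as defined on $\ell^2(D)$, put
$$\Lambda^\pm(T)=\tau(p_D\log^\pm|T|),\qquad \Lambda(T)=\Lambda^+(T)-\Lambda^-(T).$$
Here $\log^-t=\log^+(1/t)$, and $\Lambda(T)$ is defined when $\Lambda^+(T)<\infty$. Thus $\Lambda(f)=\log\det f$. Call $T$ {\it regular} if both $\Lambda^+(T)$ and $\Lambda^-(T)$ are finite. Call an operator from $\ell^2(D)$ to $\ell^2(D')$ {\it square} if $|D|=|D'|$. We need the following standard facts \cite{FK, HS}.

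\begin{enumerate}
\item[(D1)] Restricting to a smaller random set increases neither $\Lambda^+$ nor $\Lambda^-$. Multiplying on the left by a contraction increases neither $\Lambda^+$ nor $\Lambda$. On positive operators $\Lambda$ is monotone.
\item[(D2)] The operators with $\Lambda^+<\infty$ form a $*$-algebra. For square operators in it, $\Lambda(TT')=\Lambda(T)+\Lambda(T')$ and $\Lambda^\pm(T^*)=\Lambda^\pm(T)$. On a block triangular operator with square diagonal blocks, $\Lambda$ is the sum of its values on those blocks. A regular square operator has an affiliated inverse, and $\Lambda^\pm(T^{-1})=\Lambda^\mp(T)$.
\item[(D3)] On $\ell^2(D)$, let $\Lambda^+(T)<\infty$ and let $Q_k$ be uniformly bounded positive operators with $\|Q_k-Q\|_2\to0$. Then $\Lambda(c+TQ_kT^*)\to\Lambda(c+TQT^*)$ for all $c>0$.
\item[(D4)] If $X$, $X^{-1}$ and $Y$ are bounded operators on $\ell^2(D)$, then
$$\Lambda(Y)\le\Lambda(X)+\|X^{-1}\|\,|D|^{1/2}\|Y-X\|_2.$$
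\end{enumerate}
For (D3), note that $TQ_kT^*\to TQT^*$ in measure, and apply dominated convergence to the singular value functions. For (D4), apply $\log t\le t-1$ to $|X^{-1}Y|$.

\subsection{Operators Acting on Processes}

An element $A$ of $\cM$ is {\it integral} if its matrix entries are integers. Its rows and columns then have $\ell^1$-norm at most $\|A\|^2$. Hence $A$ acts on $\Tb^V$ and $\Rb^V$, and the Cauchy-Schwarz inequality and stationarity give $\|Ay\|\le\|A\|^2\|y\|$ for every real process $y$ on an extension of $\Omega$.

Such a process $y$ is {\it tame} if the matrix $\Cov(y)(v,v')=\Eb(y_vy_{v'}\,|\,\omega)$ defines an element of $\cM$. Equivalently, $\delta_v\mapsto y_v$ extends to a linear map from $\ell^2(V)$ to the $L^2$-space of the fibre over $\omega$, with norm bounded uniformly in $\omega$. Thus $Ty$ is defined by $L^2$-convergent series for every real $T\in\cM$, and the tame processes form a module over the real elements of $\cM$. The process $Ty$ is determined by $\omega$ and $y$, and
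\begin{equation}\label{E-tame}
\Cov(Ty)=T\Cov(y)T^*,\qquad \|Ty\|^2\le\|\Cov(y)\|\,\|T\|_2^2.
\end{equation}

If $T$ is injective and $y$ is tame, then conversely $y$ is determined by $\omega$ and $Ty$. Indeed, there are real $G_k\in\cM$ with $G_kT=1_{[1/k,\infty)}(|T|)$, and $\|G_kTy-y\|\to0$ by \eqref{E-tame}.

\section{Passage to the Full Torus}\label{S-torus}

In this section we express $\rh(X_f\times B_b)$ as a relative entropy of a Bernoulli shift. Let $(\omega,z,\beta)$ be the coordinates of $\Omega\times\Tb^V\times B_b$. For integral $A\in\cM$ set
$$\rho(A,b)=\rh(\Omega\times\Tb^V\times B_b\,|\,\omega,Az).$$
By Theorem~\ref{T-Seward}, this number is unchanged when $\Omega$ is enlarged, and for $a\ge0$
\begin{equation}\label{E-rho}
\rh(B_b)\le\rho(A,b)\le\rho(A,b+a)\le\rho(A,b)+a.
\end{equation}
The first inequality is an equality if $A$ is a permutation matrix, since then $\omega$ and $Az$ determine $z$.

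\begin{proposition}\label{P-torus}
If $f\in M_n(\Zb\Gamma)$ is injective on $\ell^2(V)$ and $X_f\times B_b$ is free, then $\rh(X_f\times B_b)=\rho(f,b)$.
\end{proposition}
\begin{proof}
On $X_f\times B_b\times\Omega\times\Tb^V$, with coordinates $(x,\beta,\omega,u)$, put $z=x+u$. Then $(\omega,z,\beta)$ has the product distribution and $fz=fu$. A process which determines $(z,\beta)$ given $(\omega,fz)$ therefore determines $(x,\beta)$ given $(\omega,u)$. Theorem~\ref{T-Seward} gives $\rh(X_f\times B_b)\le\rho(f,b)$.

For the converse, let $\alpha$ be a generating process for $X_f\times B_b$ with $\rH(\alpha)<\infty$, and let $\eps>0$. Regard the measure $\mu$ of $X_f\times B_b$ as a measure on the compact space $Y=\Tb^V\times B_b$. The variable $(x_o,\beta_o)$ is a limit in probability of functions of finitely many coordinates of $\alpha$. Merge all but finitely many values of $\alpha$, and then perturb its level sets. This gives a finitely valued Borel process $\alpha'$ on $Y$, continuous $\mu$-a.e., and a process $(\hat x,\hat\beta)$ whose value at $o$ is a function of finitely many coordinates of $\alpha'$, such that
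\begin{equation}\label{E-open}
\rH(\alpha')<\rH(\alpha)+\eps,\qquad \Pb\big({\rm dist}(\hat x_o,x_o)<\eps,\ \hat\beta_o=\beta_o\big)>1-\eps.
\end{equation}
These inequalities persist for invariant measures on $Y$ sufficiently weak$^*$ close to $\mu$.

Since $f^*$ is also injective, $f$ maps $\Tb^V$ onto itself, by duality. So if $z$ is Haar distributed, the lift $y$ of $fz$ has independent centered uniform coordinates, and is tame. Take real $G_k\in M_n(\cL\Gamma)$ with $fG_k=1_{[1/k,\infty)}(|f^*|)$, and put $x^k=z-G_ky\in\Tb^V$. Then $fx^k=(1-fG_k)y \bmod 1$ tends to $0$ in probability. The law of $x^k$ is invariant under translation by $X_f$, because translating $z$ by a point of $X_f$ does not change $y$. Hence this law converges to the Haar measure of $X_f$.

Fix $k$ so large that \eqref{E-open} holds for $(x^k,\beta)$, and evaluate $\alpha',\hat x,\hat\beta$ there. The lift $\hat z$ of $\hat x+G_ky$ is determined by $\alpha'$ and $fz$. As $z_o$ is uniformly distributed, $\|\hat z-\tilde z\|$ is bounded by a quantity tending to $0$ with $\eps$. By Lemma~\ref{L-round}, so is the entropy of $c=\lfloor f\tilde z-f\hat z+\frac12\rfloor$. By \eqref{E-recover}, the processes $\alpha'$, $fz$ and $c$ determine $f\tilde z$, and hence $z$. One more process of small entropy corrects $\hat\beta$ to $\beta$. Letting $\eps\to0$ gives $\rho(f,b)\le\rH(\alpha)$.
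\end{proof}

\section{Minors and Triangular Factorizations}\label{S-minors}

In this section we carry three facts of linear algebra over to $\cM$: the existence of nonzero minors, the identity for complementary minors, and the Cholesky factorization.

\begin{lemma}\label{L-thin}
Let $T\in\cM$, let $J$ be a random set with $|J|>0$, and let $\eps>0$. There is a random set $J'\subseteq J$ with $|J'|>0$ and $\|p_{J'}(T-\diag\, T)p_{J'}\|_2^2\le\eps|J'|$.
\end{lemma}
\begin{proof}
Choose a finite $F\subseteq\Gamma$ such that the entries $T((s,i),(t,j))$ with $st^{-1}\notin F$ contribute at most $\eps|J|$ to $\|T\|_2^2$. The action on $\Omega$ is free, and Borel graphs of bounded degree have finite Borel colorings. So $J$ has a finite partition into random sets $J_k$, none containing distinct points $(s,i),(t,j)$ with $st^{-1}\in F$. Then $\sum_k\|p_{J_k}(T-\diag\, T)p_{J_k}\|_2^2\le\eps\sum_k|J_k|$, and one of the $J_k$ will do.
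\end{proof}

\begin{lemma}\label{L-Ekeland}
Let $C$ be a random set and let $P\le p_C$ be a projection in $\cM$. There is a random set $D\subseteq C$ such that $P-p_D$ is regular on $\ell^2(C)$.
\end{lemma}
\begin{proof}
The pairs $(D,\kappa)$ with $D\subseteq C$ and $0\le\kappa\le1$ form a complete metric space under $|D\triangle D'|+|\kappa-\kappa'|$. Working on $\ell^2(C)$, put
$$\Psi(D,\kappa)=\Lambda(P-p_D+i\kappa)-(4n+2)\kappa.$$
The first term is the decreasing limit of the continuous functions $\frac12\Lambda((P-p_D)^2+\kappa^2+1/k)$. Thus $\Psi$ is upper semicontinuous. It is bounded above, and finite for $\kappa>0$. Ekeland's variational principle \cite{Eke} gives a pair $(D,\kappa)$ at which $\Psi$ is finite and
\begin{equation}\label{E-Ekeland}
\Psi(D',\kappa')\le\Psi(D,\kappa)+|D\triangle D'|+|\kappa-\kappa'|\quad\text{for all }(D',\kappa').
\end{equation}
It suffices to show that $\kappa=0$. Suppose that $\kappa>0$, and put $G=(P-p_D+i\kappa)^{-1}$.

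We claim that $|G(v,v)|\le4$ for all $v\in C$. Otherwise $|G(v,v)|>4$ on a random set $J$ of positive density, contained in $D$ or in $C\setminus D$. Take $J'\subseteq J$ from Lemma~\ref{L-thin} for $G$ and a small $\eps$, and let $D'=D\triangle J'$. Then
$$P-p_{D'}+i\kappa=G^{-1}(1\pm Gp_{J'}).$$
The operator $1\pm Gp_{J'}$ is block triangular, with diagonal blocks $1$ and $X=p_{J'}(1\pm G)p_{J'}$. Its inverse has norm at most $3/\kappa$, so $\|X^{-1}\|\le3/\kappa$. The diagonal entries of $X$ have modulus greater than $3$. By (D2) and (D4),
$$\Psi(D',\kappa)-\Psi(D,\kappa)=\Lambda(X)\ge(\log3-3\sqrt\eps/\kappa)\,|J'|.$$
Since $\log3>1$, this contradicts \eqref{E-Ekeland} for small $\eps$, and the claim follows.

Now $\partial_\kappa\Lambda(P-p_D+i\kappa)=-{\rm Im}\,\tau(G)\le4n$, so $\partial_\kappa\Psi\le-2$ at $(D,\kappa)$. Decreasing $\kappa$ slightly contradicts \eqref{E-Ekeland}.
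\end{proof}

\begin{lemma}\label{L-minor}
Let $A:\ell^2(C)\to\ell^2(R)$ be a bounded regular square operator, and let $R=R'\sqcup S$ be a partition into random sets.
\begin{enumerate}
\item There is a random set $C'\subseteq C$ with $|C'|=|R'|$ such that $p_{R'}Ap_{C'}$ is regular.
\item $\Lambda(A^*p_{R'})=\Lambda(A)+\Lambda(A^{-1}p_S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (D1) and (D2), the operators $A^*p_{R'}$ and $A^{-1}p_S$ are regular.

(1) Let $A^*p_{R'}=U|A^*p_{R'}|$ be the polar decomposition and put $P=UU^*$, so that $\tau(P)=|R'|$. Take $D$ from Lemma~\ref{L-Ekeland}, and let $C'=C\setminus D$. The restrictions of $P-p_D$ to $\ell^2(C')$ and $\ell^2(D)$ are $Pp_{C'}$ and $-(p_C-P)p_D$. Both are regular, hence injective. Thus $|C'|\le\tau(P)$ and $|D|\le|C|-\tau(P)$, and both must be equalities. Therefore $U^*p_{C'}$ is a regular square operator, and so is $p_{R'}Ap_{C'}=|A^*p_{R'}|U^*p_{C'}$.

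(2) The two summands of $W=A^*p_{R'}+A^{-1}p_S$ have orthogonal ranges, so $\Lambda(W)=\Lambda(A^*p_{R'})+\Lambda(A^{-1}p_S)$. The operator $AW=AA^*p_{R'}+p_S$ is block triangular, so $\Lambda(A)+\Lambda(W)=2\Lambda(A^*p_{R'})$. The two identities give (2).
\end{proof}

Call a real bounded operator $L$ on $\ell^2(S)$ {\it unipotent} if there is a finite partition $S=S_1\sqcup\dots\sqcup S_r$ into random sets with $p_{S_j}(L-1)p_{S_k}=0$ for $j\le k$. Then $L^{-1}$ is unipotent for the same partition, and $\Lambda(L)=0$. The next lemma is a finite-step form of the Szeg\H{o} formula for a random order; compare \cite{Aus}.

\begin{lemma}\label{L-Cholesky}
Let $Q$ be a real operator on $\ell^2(S)$ with $0<c\le Q\le c'$ for constants $c,c'$. After enlarging $\Omega$, there are uniformly bounded unipotent operators $L_r$ such that $\Delta_r=\diag(L_r^{-1}Q(L_r^{-1})^*)$ satisfies
$$c\le\Delta_r\le c',\qquad \|L_r\Delta_rL_r^*-Q\|_2\to0,\qquad\Lambda(\Delta_r)\to\Lambda(Q).$$
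\end{lemma}
\begin{proof}
Give the points of $S$ new independent labels, uniform in $\{1,\dots,r\}$. Let $S_j$ and $S_{\ge j}$ be the sets of points with label $j$ and with label at least $j$. Block Gaussian elimination gives $Q=L_rE_rL_r^*$, with $L_r$ unipotent and
$$E_r=\bigoplus_{j=1}^r p_{S_j}Q_jp_{S_j},\qquad Q_j=(p_{S_{\ge j}}Q^{-1}p_{S_{\ge j}})^{-1}\text{ on }\ell^2(S_{\ge j}).$$
We have $c\le Q_j\le c'$. Hence $c\le E_r\le c'$ and $\|L_r\|^2\le c'/c$. Also $\Lambda(E_r)=\Lambda(Q)$.

The operator $Q_j$ depends on the labels only through $S_{\ge j}$. Given this set, two distinct points of it both lie in $S_j$ with probability $(r-j+1)^{-2}$. Since $\|Q_j\|_2^2\le c'^2|S|(r-j+1)/r$, we get
$$\|E_r-\Delta_r\|_2^2\le c'^2|S|\,\frac{1+\log r}{r}.$$
The assertions follow from this and (D4).
\end{proof}

\section{The Row Exchange Inequality}\label{S-exchange}

In this section we compare the values of $\rho$ at two integral operators which differ in a set of rows (Theorem~\ref{T-exchange}). We first show how to store a process in independent variables with prescribed laws.

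\begin{lemma}\label{L-code}
Let $Z$ be a Bernoulli shift extending $\Omega$, and let $\xi$ be a process on $Z$ with $\rH(\xi)<\infty$. Let $\omega\mapsto\pi_\omega$ be a measurable family of probability measures on a countable set, with
$$\rH(\xi_o\,|\,\omega)<\Eb\,\rH(\pi_\omega)<\infty.$$
For every $\eps>0$, after adjoining an independent Bernoulli process $\theta$, there are processes $\zeta$ and $c$ such that:
\begin{enumerate}
\item conditionally on $Z$, the variables $\zeta_\gamma$ are independent with laws $\pi_{\gamma\omega}$;
\item $\rH(c)<\eps$, and $\xi$ is determined by $\omega,\theta,\zeta,c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\rH(\xi_o\,|\,\omega)<h<h'<\Eb\,\rH(\pi_\omega)$ and a large integer $N$. Use part of $\theta$ to partition $\Gamma$ equivariantly into ordered blocks of size $N$; for this, take $N$ disjoint random subsets of density $1/N$ and bijections between them. Use the rest of $\theta$ to draw, independently for each block $F$ and each word $x$ of length $N$ in the alphabet of $\xi$, a codeword with law $\prod_{\gamma\in F}\pi_{\gamma\omega}$. Let $\zeta|_F$ be the codeword of $\xi|_F$. Then (1) holds, even conditionally on the blocks.

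Let $\nu_\omega$ be the conditional law of $\xi_o$ given $\omega$. Call a word $x$ on $F$ typical if $\prod_{\gamma\in F}\nu_{\gamma\omega}(x_\gamma)\ge e^{-hN}$. There are at most $e^{hN}$ typical words. Call $F$ good if $\xi|_F$ is typical and no other typical word has the same codeword. On a good block, $\xi$ can be read from $\omega,\theta,\zeta$.

For a mixing action and an integrable function $\phi$, the averages $N^{-1}\sum_{\gamma\in F}\phi\circ\gamma$ tend to $\Eb\phi$ in $L^1$ as $N\to\infty$, uniformly over sets $F$ of size $N$. This follows by computing the variance when $\phi$ is bounded, and then by approximation. The process $(\omega,\xi,\zeta)$ is mixing, is independent of the blocks, and has a law not depending on $N$. Apply the preceding fact to $-\log\nu_\omega(\xi_o)$ and $-\log\pi_\omega(\zeta_o)$. For the block $F$ containing $o$, with probability tending to $1$ the word $\xi|_F$ is typical and $\prod_{\gamma\in F}\pi_{\gamma\omega}(\zeta_\gamma)\le e^{-h'N}$. Given this, another typical word has the same codeword with probability at most $e^{(h-h')N}$. So $F$ is good with probability tending to $1$.

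Let $c$ be a blank symbol on the good blocks and equal $\xi$ elsewhere. As $\rH(\xi)<\infty$, we have $\rH(c)\to0$ when $N\to\infty$.
\end{proof}

Let $A$ and $A'$ be regular integral operators on $\ell^2(V)$ whose rows agree outside a random set $S$ of density $\delta>0$. The rows of $AA'^{-1}$ outside $S$ are those of the identity. Hence $K=AA'^{-1}p_S$ is a regular operator on $\ell^2(S)$, and
\begin{equation}\label{E-K}
K^{-1}=p_SA'A^{-1}p_S,\qquad\Lambda(K)=\Lambda(A)-\Lambda(A').
\end{equation}

\begin{theorem}[Row Exchange Inequality]\label{T-exchange}
In this situation, for every $a\ge2\delta$,
$$\rho\big(A,\Lambda^-(K)+a\big)\le\rho\big(A',\Lambda^+(K)+a\big)+5\delta e^{-a/(2\delta)}.$$
The same holds with the two values of $\rho$ interchanged.
\end{theorem}

The idea is to store $\beta$ in a real process $d$ on $S$, and to move $z$ by approximately $A'^{-1}d$ to a point $z'$ for which $A'z'$ is almost known. The integer part of $Kd$ suffices to undo the move, and it becomes the new Bernoulli coordinate.

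\begin{proof}
Interchanging $A$ and $A'$ inverts $K$, so the second assertion follows from the first. Put $g=\frac12\log(2\pi e)$, and define $\lambda\ge1$ by $a=\delta(g+\log\lambda)$. Let
$$0\le b<\Lambda^-(K)+a,\qquad b'=\Lambda^+(K)+a+5\delta e^{-a/(2\delta)}.$$
As $2(2\pi e)^{1/4}<5$, we have $b'>\Lambda^+(K)+a+2\delta\lambda^{-1/2}$. By \eqref{E-rho} it suffices to prove $\rho(A,b)\le\rho(A',b')$. We may assume that the right side is finite. Fix $\eps>0$.

\smallskip
{\it Step 1: a stable code for $A'$.}
On $\Omega\times\Tb^V\times B_{b'}$, with coordinates $(\omega,z',\beta')$, choose a process $\alpha'$ with $\rH(\alpha')<\rho(A',b')+\eps$ which generates together with $\omega$ and $A'z'$. Let $\eps_1>0$ be small in terms of $\eps$, $A$, $A'$ and the alphabet of $\beta'$, as required in Step 5.

The variable $(\tilde z'_o,\beta'_o)$ is a bounded measurable function of $(\alpha',\omega,A'z')$. Approximate it in $L^2$ by a finite sum of products $\phi(\alpha',\omega)\psi(A'z')$, with $\phi$ bounded and $\psi$ continuous, and round the last coordinate. We obtain $\eps_2\in(0,\eps_1)$ with the following property.
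\begin{enumerate}
\item[($*$)] Let $y'$ be a $\Tb^V$-valued process on an extension of $\Omega\times\Tb^V\times B_{b'}$, such that $A'z'-y'$ is congruent modulo $1$ to a real process of norm less than $\eps_2$. Then $\alpha',\omega,y'$ determine processes $\hat z,\hat\beta$ with $\|\hat z-\tilde z'\|<\eps_1$ and $\Pb(\hat\beta_o\ne\beta'_o)<\eps_1$.
\end{enumerate}

\smallskip
{\it Step 2: choice of a covariance.}
All operators in this step act on $\ell^2(S)$. For $M\ge1$ put
$$\varphi(t)=\min(M,\max(1,1/t)),\qquad Q=\lambda^2\varphi(|K|)^2.$$
As $M\to\infty$, the number $\delta g+\frac12\Lambda(Q)$ tends to $a+\Lambda^-(K)$. Fix $M$ for which it exceeds $b$. We have $Q\ge\lambda^2$ and $KQK^*\le\lambda^2\max(1,|K^*|)^2$. Thus $\Sigma_\infty=(1+\lambda^{-2})Q+1$ satisfies $\Sigma_\infty\le(1+2\lambda^{-2})Q$, and
$$\lambda+K\Sigma_\infty K^*\le(\lambda+\lambda^2+2)\max(1,|K^*|)^2\le(\lambda+1)^2\max(1,|K^*|)^2.$$
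It follows that
$$\delta(g+\lambda^{-1/2})+\tfrac12\Lambda(\lambda+K\Sigma_\infty K^*)\le\Lambda^+(K)+a+2\delta\lambda^{-1/2}<b'.$$
By Lemma~\ref{L-Cholesky} and (D3), after enlarging $\Omega$ there are a unipotent $L$ and a bounded diagonal $\Delta\ge\lambda^2$ such that, with $\Sigma=(1+\lambda^{-2})L\Delta L^*+1$,
\begin{equation}\label{E-budget}
b<\delta g+\tfrac12\Lambda(\Delta),\qquad\delta(g+\lambda^{-1/2})+\tfrac12\Lambda(\lambda+K\Sigma K^*)<b'.
\end{equation}

Let $q\le p_S$ be the spectral projection of $|A'^{-1}p_S|$ for $[0,k]$. Then $U=A'^{-1}q$ is real and bounded, $A'U=q$ and $AU=Kq$. Put $Q'=\lambda+Kq\Sigma qK^*$, a bounded operator. Since $q\to p_S$ as $k\to\infty$, by (D3) we can fix $k$ so that
\begin{equation}\label{E-cutoff}
\|\Sigma\|^{1/2}\|p_S-q\|_2<\eps_2,\qquad\delta(g+\lambda^{-1/2})+\tfrac12\Lambda(Q')<b'.
\end{equation}

\smallskip
{\it Step 3: storing $\beta$ and moving $z$.}
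We now work on $\Omega\times\Tb^V\times B_b$, with coordinates $(\omega,z,\beta)$, and successively adjoin independent Bernoulli processes $\theta_1,\dots,\theta_4$.

Suppose that $Y$ is a centered Gaussian variable of variance $\sigma^2$ and that $u$ is independent and uniform on $[0,1)$. Then $\lfloor Y+u\rfloor$ has mean $0$ and variance at most $\sigma^2+\frac14$. Its entropy is at least the differential entropy of $Y+u$, hence at least $g+\log\sigma$. Prescribe this law, with $\sigma^2=\Delta(v,v)$, independently at each $v\in S$, and prescribe the value $0$ outside $S$. By \eqref{E-budget} and Lemma~\ref{L-code} we get an integer process $\zeta$ with this conditional law, and a process $c_1$ with $\rH(c_1)<\eps$, such that $\omega,\theta_1,\zeta,c_1$ determine $\beta$.

Let $\theta_2$ be Haar distributed on $\Tb^V$. Let $\eta$ be the lift of $p_S(A'z+\theta_2-L\zeta)$ to $[-\frac12,\frac12)^V$, and put
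$$d=L\zeta+\eta,\qquad\text{so that}\qquad d\equiv p_S(A'z+\theta_2)\pmod 1.$$
Given $\omega$, the processes $z,\zeta,\eta$ are independent, and $\eta$ has independent uniform coordinates on $S$. Hence $d$ is tame, with $\Cov(d)\le\Sigma$. Moreover $\omega$ and $d$ determine $\zeta$: the identity $\zeta=\lfloor d-(L-1)\zeta+\frac12\rfloor$ recovers it one block at a time, as $L$ is unipotent.

Define $z'=z-Ud\in\Tb^V$. Since $z$ is independent of $(\omega,d)$, the process $z'$ is Haar distributed and independent of $\omega$.

\smallskip
{\it Step 4: the new Bernoulli coordinate.}
Let $\theta_3$ have independent coordinates uniform on $[0,1)$, and put
$$t=Kqd,\qquad s=\lfloor t+\theta_3\rfloor.$$
Both vanish outside $S$. Given $\omega$ and $t$, the coordinates of $s-t$ are independent and centered, with variance at most $\frac14$. So $\Cov(s)\le Q'$.

By Lemma~\ref{L-Cholesky} and \eqref{E-cutoff}, after enlarging $\Omega$ again there are a unipotent $L'$ and a bounded diagonal $\Delta'\ge\lambda$ on $\ell^2(S)$ with
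$$\diag\,\Cov(L'^{-1}s)\le\Delta',\qquad\delta(g+\lambda^{-1/2})+\tfrac12\Lambda(\Delta')<b'.$$
Put $\xi=\lfloor L'^{-1}s\rfloor$. As $\xi=s+\lfloor(L'^{-1}-1)s\rfloor$, the processes $\omega$ and $\xi$ determine $s$, again one block at a time.

If $Y$ is any real random variable with $\Eb Y^2\le\sigma^2$, then the entropy of $\lfloor Y\rfloor$ is the differential entropy of $\lfloor Y\rfloor+u$, with $u$ as in Step 3. The Gaussian maximizes entropy for a given second moment, so this is at most $g+\log(\sigma+1)$. Therefore $\rH(\xi)<\infty$ and
$$\rH(\xi_o\,|\,\omega)\le\delta(g+\lambda^{-1/2})+\tfrac12\Lambda(\Delta')<b'.$$
Lemma~\ref{L-code} gives a process $\beta'$ with the law of $B_{b'}$, independent of everything constructed so far, and a process $c_2$ with $\rH(c_2)<\eps$, such that $\omega,\theta_4,\beta',c_2$ determine $\xi$. The triple $(\omega,z',\beta')$ has the product distribution, so we may evaluate $\alpha'$ at it.

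\smallskip
{\it Step 5: decoding.}
Suppose that $\omega$, $\theta_1,\dots,\theta_4$, $Az$, $\alpha'$, $c_1$ and $c_2$ are known. We recover $(z,\beta)$ using three more processes $c_3,c_4,c_5$.

The process $y'=(1-p_S)Az-p_S\theta_2$ is known. Since $A$ and $A'$ agree outside $S$,
$$y'\equiv A'z-d,\qquad A'z'-y'\equiv(p_S-q)d\pmod1.$$
By \eqref{E-tame} and \eqref{E-cutoff}, $\|(p_S-q)d\|<\eps_2$. So ($*$) provides $\hat z$ and $\hat\beta$. Let $c_3$ correct $\hat\beta$ to $\beta'$. We then know $\xi$, and hence $s$.

The process $w=\tilde z'+Ud$ is tame and congruent to $z$. Thus $Aw=A\tilde z'+t$ is known modulo $1$. Furthermore
$$\lfloor Aw-A\hat z+\theta_3\rfloor=s+c_4,\qquad\text{where}\quad c_4=\big\lfloor\{t+\theta_3\}+A(\tilde z'-\hat z)\big\rfloor.$$
Given $c_4$, we know $Aw$ by \eqref{E-recover}. As $A$ is injective, we know $w$, and hence $z$.

Finally, $y=A'w-d$ is congruent to $y'$, and so is known modulo $1$. Put
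$$c_5=\lfloor y-A'\hat z+\theta_3\rfloor=\big\lfloor\theta_3+A'(\tilde z'-\hat z)-(p_S-q)d\big\rfloor.$$
Given $c_5$, we know $y$ by \eqref{E-recover}. Hence we know $d=A'w-y$, then $\zeta$, and then $\beta$.

The coordinates of $\{t+\theta_3\}$ and of $\theta_3$ are uniform on $[0,1)$. The processes added to them in $c_4$ and $c_5$ have norms at most $\|A\|^2\eps_1$ and $(\|A'\|^2+1)\eps_1$. By Lemma~\ref{L-round}, we could therefore choose $\eps_1$ in Step 1 so that each of $c_3,c_4,c_5$ has entropy less than $\eps$. Theorem~\ref{T-Seward} removes the auxiliary processes, and gives
$$\rho(A,b)\le\rH(\alpha')+\sum_{j=1}^5\rH(c_j)<\rho(A',b')+6\eps.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{T-main} and Consequences}\label{S-proof}

We now apply Theorem~\ref{T-exchange} along a chain of minors of $f$.

\begin{proof}[Proof of Theorem~\ref{T-main}]
Either hypothesis implies that
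\begin{equation}\label{E-threshold}
\Lambda(f^{-1}p_D)\le b\quad\text{for every random set }D.
\end{equation}
Under (i) this follows from (D1). Under (ii) we have $\Lambda(f^{-1}p_D)\le\frac12(\|f^{-1}p_D\|_2^2-|D|)\le0$. Taking $D=V$ shows in particular that $b+\log\det f\ge0$.

Fix $\eps>0$ and a large integer $m$, and put $\delta=n/m$. Choose random sets $V=R_0\supseteq\dots\supseteq R_m=\emptyset$ such that each $S_j=R_{j-1}\setminus R_j$ has density $\delta$. By Lemma~\ref{L-minor}(1) there are random sets $V=C_0\supseteq\dots\supseteq C_m=\emptyset$ such that each $f_j=p_{R_j}fp_{C_j}$ is a regular square operator. Take a measurable equivariant permutation $\phi$ of $V$ carrying $S_j$ onto $C_{j-1}\setminus C_j$ for every $j$. Define integral operators $A_j$ by
$$(A_jx)_v=\begin{cases}(fx)_v&\text{if }v\in R_j,\\ x_{\phi(v)}&\text{if }v\notin R_j.\end{cases}$$
Then $A_0=f$, and $A_m$ is a permutation matrix. The operator $A_j$ is block triangular, with diagonal blocks $f_j$ and a unitary. So it is regular, $\Lambda(A_j)=\Lambda(f_j)$, and $A_j^{-1}p_{R_j}=f_j^{-1}$.

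The rows of $A_{j-1}$ and $A_j$ agree outside $S_j$. Let $K_j=A_{j-1}A_j^{-1}p_{S_j}$. By \eqref{E-K}, $K_j^{-1}$ is the product of the partial isometry $p_{S_j}A_j$ and $f_{j-1}^{-1}p_{S_j}$. The last operator is bounded below by $\|f\|^{-1}$, and $\|f\|\ge1$. Hence
$$\Lambda^-(K_j)\le\Lambda^+(f_{j-1}^{-1}p_{S_j})\le\Lambda(f_{j-1}^{-1}p_{S_j})+\delta\log\|f\|.$$
Using Lemma~\ref{L-minor}(2) twice, together with (D1) and \eqref{E-threshold}, we get
\begin{align*}
\Lambda(f_{j-1})+\Lambda(f_{j-1}^{-1}p_{S_j})&=\Lambda(p_{C_{j-1}}f^*p_{R_j})\le\Lambda(f^*p_{R_j})\\
&=\Lambda(f)+\Lambda(f^{-1}p_{V\setminus R_j})\le\Lambda(f)+b.
\end{align*}

Put $b_j=b+2\eps+\Lambda(f)-\Lambda(f_j)$. By \eqref{E-K}, $b_j-b_{j-1}=\Lambda(K_j)$. The last two displays give
$$a_j:=b_{j-1}-\Lambda^-(K_j)=b_j-\Lambda^+(K_j)\ge2\eps-\delta\log\|f\|.$$
For large $m$ we thus have $a_j\ge\eps\ge2\delta$ for all $j$. By Theorem~\ref{T-exchange}, each of $\rho(A_{j-1},b_{j-1})$ and $\rho(A_j,b_j)$ exceeds the other by at most $5\delta e^{-\eps/(2\delta)}$. Since $\rho(A_m,b_m)=\rh(B_{b_m})$, summing over $j$ yields
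$$\big|\rho(f,b+2\eps)-\rh(B_{b+2\eps+\log\det f})\big|\le5n\,e^{-\eps m/(2n)}.$$
Let $m\to\infty$ and then $\eps\to0$, using \eqref{E-rho} and \eqref{E-Bernoulli}. We obtain $\rho(f,b)=\rh(B_{b+\log\det f})$. The system $X_f\times B_b$ is free, so Proposition~\ref{P-torus} finishes the proof.
\end{proof}

Freeness was used only in the last line. With $b=\Lambda^-(f)$ we therefore have, whenever $\det f>0$,
\begin{equation}\label{E-endpoint}
\rho(f,\Lambda^-(f))=\min(\Lambda^+(f),\hsup(\Gamma)).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{C-sofic}]
Here $\det f\ge1$ and $\hsup(\Gamma)=\infty$, so the two equalities are cases of Theorem~\ref{T-main}. By \eqref{E-rho} and \eqref{E-endpoint}, $\Lambda^+(f)-\Lambda^-(f)\le\rho(f,0)\le\Lambda^+(f)$. Now apply Proposition~\ref{P-torus}.
\end{proof}

For a lopsided $f\in\Zb\Gamma$, the geometric series shows that $f^{-1}$ has $\ell^1$-norm at most $1$, so (ii) holds. For the free group on $s,t$ and $f=4-s-s^{-1}-t-t^{-1}$, one has $(f^{-1})_\gamma=\frac38\,3^{-|\gamma|}$, where $|\gamma|$ is the word length. Thus $\|f^{-1}\|_2^2=\frac{15}{64}$, and the action is free by Theorem~\ref{T-iso}. So the Rokhlin entropy of this harmonic model is $\log\det f$, which is also its sofic entropy \cite{Hay16}.

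Formula \eqref{E-endpoint} also turns a determinant smaller than one into a bound on all finite Rokhlin entropies of free ergodic actions of the group.

\begin{corollary}
If $f\in M_n(\Zb\Gamma)$ and $0<\det f<1$, then $\hsup(\Gamma)\le\tau(\log^+|f|)$.
\end{corollary}
\begin{proof}
By \eqref{E-Bernoulli}, \eqref{E-rho} and \eqref{E-endpoint}, $\min(\Lambda^-(f),\hsup(\Gamma))\le\Lambda^+(f)$. By hypothesis $\Lambda^+(f)<\Lambda^-(f)$.
\end{proof}

\section{The Bernoulli Property}\label{S-iso}

In this section we prove Theorem~\ref{T-iso}. As in \cite{Hay21}, we convolve an independent process with an $\ell^2$ inverse of $f$. Here the convolution serves as a measurable section of $f:\Tb^V\to\Tb^V$.

\begin{proof}[Proof of Theorem~\ref{T-iso}]
The operator $f$ has dense range in $\ell^2(V)$, so $f$ and $f^*$ are injective. Hence $f:\Tb^V\to\Tb^V$ is surjective and preserves Haar measure. If $y\in\Tb^V$ is Haar distributed, the coordinates of $\tilde y$ are independent, bounded and centered. The rows of $f^{-1}$ are square-summable, so the series defining $f^{-1}\tilde y$ converge in $L^2$. Thus $\sigma(y)=f^{-1}\tilde y\bmod1$ is an almost everywhere defined equivariant map, and $f\sigma(y)=y$. The equivariant map
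$$\Tb^V\to X_f\times\Tb^V,\qquad z\mapsto(z-\sigma(fz),\,fz)$$
has inverse $(x,y)\mapsto x+\sigma(y)$. The image of Haar measure is invariant under translations of the first coordinate, and its second marginal is Haar measure. So it is the product measure. This proves the first assertion.

In particular $X_f$ is a factor of a Bernoulli shift. For amenable $\Gamma$, a free factor of a Bernoulli shift is Bernoulli \cite{OW}. Its entropy is $\log\det f$, by Corollary~\ref{C-sofic} and the additivity of classical entropy.

Finally, every element of infinite order acts on $X_f$ as a mixing transformation. If $X_f\ne0$, its set of fixed points is therefore null.
\end{proof}

\appendix

\section{Completely Positive Entropy without the Bernoulli Property}

We prove Theorem~\ref{T-example} by concatenating infinitely many trace codes. The obstruction is a failure of the concentration of measure enjoyed by factors of Bernoulli shifts; compare \cite{MS}.

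Let $\Fb_2=\Kb_0\subseteq\Kb_1\subseteq\cdots$ be the fields with $q_k=2^{2^k}$ elements, and let $\Tr_k:\Kb_k\to\Kb_{k-1}$ be the trace. Put
$$\Gamma=\bigoplus_{j\ge1}\Kb_j^\times,\qquad F_k=\bigoplus_{1\le j\le k}\Kb_j^\times,\qquad\Gamma_k=\bigoplus_{j>k}\Kb_j^\times.$$
Let $X$ be the set of functions $x=u_0:\Gamma\to\Fb_2$ for which there are $u_k:\Gamma_k\to\Kb_k$ and $a_k:\Gamma_k\to\Kb_{k-1}$, for all $k\ge1$, with
\begin{equation}\label{E-trace}
u_{k-1}(g,h)=\Tr_k(g\,u_k(h))+a_k(h)\qquad(g\in\Kb_k^\times,\ h\in\Gamma_k).
\end{equation}
This is a closed subgroup of $\Fb_2^\Gamma$. It is invariant: shifting by $(\gamma_j)_j$ replaces $u_k$ and $a_k$ by translates of $\gamma_1\cdots\gamma_k u_k$ and $\gamma_1\cdots\gamma_{k-1}a_k$.

For $u\ne0$, the function $g\mapsto\Tr_k(gu)$ on $\Kb_k^\times$ takes each value at most $q_{k-1}<q_k-1$ times. In particular it is not constant. So $u_k$ and $a_k$ are unique, and $u_k(o)$ is an additive function of $x|_{F_k}$. It takes every value in $\Kb_k$, as one sees by letting $u_{k+1}=0$ and choosing $a_{k+1}$ freely. The same count, applied inductively in \eqref{E-trace}, shows that
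\begin{equation}\label{E-distance}
u_k(o)\ne0\quad\Longrightarrow\quad|\{\gamma\in F_k:x_\gamma\ne0\}|\ge c\,|F_k|,
\end{equation}
where $c=\prod_{j\ge1}\big(1-\frac{q_{j-1}}{q_j-1}\big)>0$.

\begin{proof}[Proof of Theorem~\ref{T-example}]
Let $Y_k$ be the group of points of $X$ supported in $F_k$. Given $x\in X$, repeat $x|_{F_k}$ on every coset of $F_k$ in $F_{k+1}$ and extend by zero. The result satisfies \eqref{E-trace} with $u_{k+1}=0$, and so lies in $Y_{k+1}$. Hence $\bigcup_kY_k$ is dense in $X$.

Choose a linear complement $W_k$ of $Y_k$ in $\Fb_2^{F_k}$. As a $\Gamma_k$-system,
$$X=Y_k^{\Gamma_k}\times(X\cap W_k^{\Gamma_k}),$$
and the first factor is Bernoulli. A factor of $X$ with zero entropy for $\Gamma$ has zero entropy for the finite-index subgroup $\Gamma_k$. The Pinsker algebra of a product is the product of the Pinsker algebras \cite{GTW}, so the sets in such a factor are invariant under translation by $Y_k$. This holds for every $k$, so by density they are null or conull. Thus $X$ has completely positive entropy, and in particular is ergodic.

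The action is faithful: an element outside $F_1$ moves the point $1_{F_1}\in X$, and an element $\gamma_1\ne1$ of $F_1$ multiplies $u_1(o)$ by $\gamma_1$. So the fixed points of a nontrivial element form a proper closed subgroup. It is invariant since $\Gamma$ is abelian, and hence null by ergodicity. Thus the action is free.

Suppose that the Haar distributed point $x\in X$ is a process on a Bernoulli shift with coordinate process $\beta$. For some $j$ there is an $\Fb_2$-valued process $x'$ such that $x'_o$ depends only on $\beta|_{F_j}$ and $\Pb(x'_o\ne x_o)<c/4$. For $k>j$, let $H$ be an additive subgroup of index two in $\Kb_k$. Let $\psi$ be the normalized Hamming distance, on $\Fb_2^{F_k}$, to the set of restrictions of points of $X$ with $u_k(o)\in H$. By \eqref{E-distance}, $\psi(x|_{F_k})$ is $0$ with probability $\frac12$ and is at least $c$ otherwise. Therefore
$$\Eb|\psi(x|_{F_k})-r|\ge c/2\qquad\text{for every }r\in\Rb.$$
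On the other hand, $x'|_{F_k}$ consists of $N=|F_k|/|F_j|$ independent blocks, and changing one block changes $\psi$ by at most $1/N$. By the Efron-Stein inequality, $\psi(x'|_{F_k})$ has variance at most $1/N$. Taking $r$ to be its mean gives $c/2\le c/4+N^{-1/2}$, which is false for large $k$.
\end{proof}

The group $X$ above is not of the form $X_f$ with $f$ injective and $\Gamma$ finitely generated, and we leave open whether such an example can be found among the actions $X_f$.

\end{document}
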